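\documentclass{amsart}

\usepackage{amssymb}
\usepackage{enumerate}
\usepackage{hyperref}

\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\supp}{supp}

\newcommand\foe{\mathfrak f}
\newcommand\goe{\mathfrak g}
\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\C{\mathbb C}
\newcommand\eps{\varepsilon}

\theoremstyle{plain}
  \newtheorem{theorem}{Theorem}
  \newtheorem{lemma}{Lemma}
  \newtheorem{corollary}{Corollary}
\theoremstyle{definition}
  \newtheorem{example}{Example}
\theoremstyle{remark}
  \newtheorem*{remark*}{Remark}

\numberwithin{equation}{section}

\begin{document}

\title[The h-principle for rank two distributions]{The h-principle for rank two distributions of Cartan type and of maximal growth}
\author{Claude}
\date{Autonomous unpublished manuscript}

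\begin{abstract}
We prove that rank two distributions of Cartan type satisfy the parametric, relative and $C^0$-dense h-principle on every $5$-manifold, open or closed.
The same is shown for rank two distributions of maximal growth in every dimension $n\geq4$.
In particular, Engel structures satisfy the complete h-principle, and every parallelizable manifold of dimension at least four carries a rank two distribution of maximal growth.
\end{abstract}

\maketitle

\section{Introduction}\label{S:intro}

Let $\xi\subseteq TM$ be a rank two distribution on a smooth $n$-manifold.
One says that $\xi$ has maximal growth if the iterated Lie brackets of its sections are, at every point, as independent as skew symmetry, the Jacobi identity and the dimension of $M$ permit.
The growth vector is then the sequence $(2,3,5,8,14,\dotsc)$ cut off at $n$.
For $n=3$ these are the contact structures, and for $n=4$ the Engel structures.
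For $n=5$ they are the distributions of Cartan type, or $(2,3,5)$ distributions, whose local geometry was worked out in \cite{C10}.

This paper is concerned with their global theory.
Which manifolds carry such distributions, when can one be extended across a ball, and what is the homotopy type of the space they form?

Dave and Haller \cite{DH19} determined the orientable $5$-manifolds and $2$-plane bundles for which the topological obstructions to a distribution of Cartan type vanish.
On open manifolds they deduced existence from Gromov's theorem.
They left open whether the h-principle holds on closed $5$-manifolds, and whether it holds for the pair $(D^5,S^4)$.
More recently, a preprint of Adachi \cite{A25} asserts that a formal solution on any $5$-manifold yields a distribution of Cartan type, and that two formally homotopic distributions of Cartan type are homotopic.
These are statements about path components. We will not use them.

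In dimension four, Vogel \cite{V09} constructed Engel structures on all parallelizable manifolds, and Casals, P\'erez, del Pino and Presas \cite{CPPP17} showed that the map from genuine to formal Engel structures is surjective on homotopy groups.
Classification results are known for two subclasses, the loose \cite{CPP20} and the overtwisted \cite{PV20} Engel structures.
Whether all Engel structures satisfy the h-principle has remained a basic open problem, see for instance \cite{K22}.
In higher dimensions, Kazarian and Shapiro \cite{KS07} asked if every closed parallelizable manifold admits distributions of maximal growth of every rank.
For rank at least three, Mart\'\i nez-Aguinaga \cite{MA23} answered this by proving the complete h-principle.
He also showed that in rank two the differential relation is never ample, so that Gromov's convex integration theorem does not apply to it.

We will show that rank two distributions of maximal growth satisfy the parametric, relative and $C^0$-dense h-principle on every manifold of dimension $n\geq4$, see Theorem~\ref{T:main} in Section~\ref{S:almost}.
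This settles both questions of Dave and Haller, the problem about Engel structures, and the remaining case of the question of Kazarian and Shapiro, see Section~\ref{S:app}.
The range of dimensions is optimal, since Bennequin's theorem \cite{B83} rules out the h-principle for $n=3$.
In view of \cite{MA23}, contact structures on $3$-manifolds are thus the only distributions of maximal growth, of any rank $\geq2$, for which the h-principle fails.

The proof treats brackets of length $2,3,4,\dotsc$ in turn.
Length two is an ample problem.
If the brackets of length at most $s\geq2$ are independent, then at small scales the manifold resembles a free nilpotent group of step $s$.
The brackets of length $s+1$ of a perturbed distribution are then governed by a linear operator, the curvature of an abelian connection over that group.
In Section~\ref{S:princ} we solve the corresponding linear problem.
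Ampleness fails because an oscillation in one direction changes just one column of the curvature matrix, and this column is confined to a half space.
We get around this by concentrating the oscillation near submanifolds of codimension two.
Near these, a second column can be changed as well, and the half space can be turned around.
Section~\ref{S:h} transfers the solution from the group to the manifold.

Several ingredients have well known ancestors.
The linear operator is a form of Rumin's differential on $1$-forms \cite{R05}, and rescaled abelian connections were used in \cite[Section~4]{DH19} to produce examples.
The corrugation in Lemma~\ref{L:corr} is familiar from the Nash--Kuiper theory, cf.\ \cite{CDS12}.
The logarithmic cut-off in Lemma~\ref{L:top} is a weighted version of the one behind Gromov's weak flexibility lemma, see \cite{G86,BH22}.
Lemma~\ref{L:chart} is a case of the usual nilpotent approximation \cite{RS76,B96}.
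A different extension of convex integration to non-ample relations can be found in \cite{MAP21}.

\section{Almost generic rank two distributions}\label{S:almost}

For a $2$-dimensional vector space $V$, let $\foe(V)=\bigoplus_{k\geq1}\foe_k(V)$ denote the free Lie algebra generated by $V$, graded by length.
Put $n_k:=\dim\foe_1(V)+\dots+\dim\foe_k(V)$, so that $n_1=2$, $n_2=3$, $n_3=5$, $n_4=8$.
Let $M$ be a manifold of dimension $n\geq4$, and define $r\geq3$ by $n_{r-1}<n\leq n_r$.
All manifolds are without boundary.

If $\xi\subseteq TM$ is a rank two distribution, we write $\xi^k$ for the span of the brackets of length at most $k$ of its sections.
We call $\xi$ \emph{generic up to step $s$} if $\xi^k$ has constant rank $\min(n_k,n)$ for all $k\leq s$.
Maximal growth means generic up to step $r$.
If $\xi$ is generic up to step $s<r$, then the Lie bracket induces a vector bundle homomorphism, the Levi map
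$$
L_{s+1}(\xi)\colon\foe_{s+1}(\xi)\to TM/\xi^s,\qquad w\mapsto w(X,Y)\mod\xi^s.
$$
Here $X,Y$ is a local frame of $\xi$, and $w$ is regarded as a Lie polynomial.
The distribution is generic up to step $s+1$ iff this map has maximal rank at every point.

An \emph{almost generic rank two distribution} is a tuple $\sigma=(\xi,F_2,\dotsc,F_r)$ consisting of a rank two distribution $\xi=\eta^1$ and vector bundle homomorphisms of maximal rank,
$$
F_k\colon\foe_k(\xi)\to TM/\eta^{k-1},\qquad k=2,\dotsc,r,
$$
where $\eta^k\subseteq TM$ is defined recursively as the preimage of the image of $F_k$.
Such tuples are the sections of a fiber bundle $\mathcal A\to M$.
Forgetting the last entries one at a time, we obtain a tower of fiber bundles
$$
\mathcal A=\mathcal A_r\to\mathcal A_{r-1}\to\dots\to\mathcal A_1=\Gr_2(M).
$$
We say that $\sigma$ is \emph{holonomic up to step $s$} on an open set if $F_k=L_k(\xi)$ there for $2\leq k\leq s$, and \emph{holonomic} if this holds for $s=r$.
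The space $\mathcal C$ of rank two distributions of maximal growth is thereby identified with the subspace of holonomic sections in $\Gamma(\mathcal A)$.

For $n=5$, a section of $\mathcal A$ is a flag $\xi\subseteq\eta\subseteq TM$ together with isomorphisms $\Lambda^2\xi\cong\eta/\xi$ and $\xi\otimes\Lambda^2\xi\cong TM/\eta$.
This is the reduction of structure group considered in \cite[Section~3]{DH19}.
For $n=4$, the kernel of $F_3$ singles out a line field in $\xi$, and we recover the usual notion of a formal Engel structure.

The following is our main result.

\begin{theorem}\label{T:main}
Let $M$ be a manifold of dimension $n\geq4$, let $P$ be a manifold of parameters, and let $A\subseteq M\times P$ be closed.
Suppose $\sigma$ is a smooth family of almost generic rank two distributions on $M$, parametrized by $P$, which is holonomic in a neighborhood of $A$.
Then there exists a smooth homotopy of such families, $\sigma_u$, $0\leq u\leq1$, with the following properties:
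\begin{enumerate}[(a)]
\item $\sigma_0=\sigma$, and the homotopy is stationary in a neighborhood of $A$.
\item $\sigma_1$ is holonomic on all of $M\times P$.
\item The plane fields underlying $\sigma_u$ remain in any prescribed $C^0$-neighborhood of the plane field underlying $\sigma$.
\end{enumerate}
In particular, the inclusion $\mathcal C\to\Gamma(\mathcal A)$ is a weak homotopy equivalence.
\end{theorem}

The last assertion follows in the usual way.
A class in $\pi_q(\Gamma(\mathcal A),\mathcal C)$ can be represented by a smooth family over $P=\R^q$ which is holonomic for $|p|\geq1/2$, and one takes $A=M\times\{|p|\geq1\}$.

\begin{remark*}
Let $\mathcal R\subseteq J^{r-1}\Gr_2(M)$ be the open differential relation expressing maximal growth.
The Levi maps define a natural bundle map $\mathcal R\to\mathcal A$.
For $M=\R^n$, the map $\mathcal C\to\Gamma(\mathcal R)$ is a weak homotopy equivalence by Gromov's h-principle for open manifolds \cite[Section~7.2]{EM02}, and so is $\mathcal C\to\Gamma(\mathcal A)$ by Theorem~\ref{T:main}.
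Hence $\mathcal R\to\mathcal A$ is a weak homotopy equivalence on each fiber over $M$; for $n=5$ see also \cite[Lemma~8]{DH19}.
It follows that $\mathcal C\to\Gamma(\mathcal R)$ is a weak homotopy equivalence for every $M$.
The choice between the two notions of formal solution is therefore immaterial.
\end{remark*}

\section{Principal connections over nilpotent groups}\label{S:princ}

Throughout this section we fix an integer $s\geq2$.
Let $\foe$ be the free Lie algebra on two generators $X,Y$, and put $W:=\foe_{s+1}$.

Consider a manifold equipped with two vector fields, also denoted by $X$ and $Y$, and a pair $\beta=(a,b)$ of functions with values in a vector space $E$.
We regard $\beta$ as a partial connection on the trivial principal $E$-bundle, with horizontal lifts $X+a$ and $Y+b$.
For $w\in\foe$ we define an $E$-valued function $D_w\beta$ by
$$
w(X+a,Y+b)=w(X,Y)+D_w\beta.
$$
Equivalently,
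\begin{equation}\label{E:D}
D_X\beta=a,\qquad D_Y\beta=b,\qquad D_{[v,w]}\beta=v(X,Y)D_w\beta-w(X,Y)D_v\beta.
\end{equation}
Let $D\beta$ denote the $\Hom(W,E)$-valued function $w\mapsto D_w\beta$.
Its entries are universal linear combinations of $s$-fold derivatives of $a$ and $b$ along $X$ and $Y$.
Derivatives along $X$ and $Y$ will be called \emph{horizontal}.
If $\beta$ is viewed as a function with values in $\Hom(\foe_1,E)$, then $D$ does not depend on the basis $X,Y$ of $\foe_1$.
For a function $\phi$ we write $d\phi:=(X\phi,Y\phi)$.
By \eqref{E:D} we have $D_wd\phi=w(X,Y)\phi$, and therefore
\begin{equation}\label{E:gauge}
Dd\phi=0\quad\text{if all brackets of $X$ and $Y$ of length $s+1$ vanish.}
\end{equation}

Let $G$ be the simply connected Lie group with Lie algebra $\goe:=\foe/\bigoplus_{k>s}\foe_k$, equipped with the left invariant vector fields $X$ and $Y$.
Since $\goe$ has rational structure constants, $G$ contains a cocompact lattice $\Gamma$, see \cite[Theorem~2.12]{R72}.
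Put
$$
Q:=(\Gamma\backslash G)\times\R.
$$
The fields $X$ and $Y$ descend to the first factor, and the second factor serves as a parameter.
The aim of this section is the following linear h-principle.

\begin{theorem}\label{T:linear}
Suppose $F\colon Q\to\GL(W)$ and $\Delta\colon Q\to\End(W)$ are smooth, $\Delta$ has compact support, and $O$ is an open neighborhood of $\supp\Delta$.
Then there exists a $W$-valued pair $\beta$, compactly supported in $O$, such that $F+\Delta+D\beta$ is invertible at every point.
\end{theorem}

We begin by sorting the operators $D_w$ on $G$ by their order in the ordinary sense.
Let $W_j\subseteq W$ be the subspace of all $w$ for which $D_w$ has order at most $j$.
For $\tau\in\goe^*$ and $c\in\R^2$, the principal symbol provides a linear form $\ell_{\tau,c}\in W_j^*$.
It is characterized by
$$
\ell_{\tau,c}(w)=D_w(c\,h^j/j!)(g)
$$
whenever $h$ is a function which vanishes at $g\in G$ and has differential $\tau$ there, with respect to the left invariant trivialization.
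By definition of the order, these forms span the annihilator of $W_{j-1}$ in $W_j^*$.

Given a basis $X,Y$ of $\foe_1$, let $t\colon G\to\R$ be the homomorphism with $Xt=0$ and $Yt=1$.
The function $D(t^s/s!,0)$ is constant, and we denote its value by $\ell_0\in W^*$.
Since $D_{\ad_Y^sX}(a,0)=Y^sa$, we have $\ell_0\neq0$.

\begin{lemma}\label{L:symbol}
We have $W_0=0$ and $W_{s-1}\neq W_s=W$.
The annihilator of $W_{s-1}$ is spanned by the forms $\ell_0$ associated with the various bases of $\foe_1$.
\end{lemma}

\begin{proof}
The free nilpotent group of step $s+1$ is a trivial principal $W$-bundle over $G$, and its left invariant generators are invariant lifts of $X$ and $Y$.
This gives a $W$-valued pair $\beta$ with $D\beta=I$.
Hence $D_w\neq0$ for $0\neq w\in W$.
As $D_w$ annihilates constants, it cannot have order zero.
Thus $W_0=0$.

Clearly $W_s=W$, and the symbol of order $s$ depends on $\tau|_{\foe_1}$ only.
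If this restriction is non-zero, choose the basis such that $\tau(X)=0$ and $\tau(Y)=1$.
Then $\ell_{\tau,c}=D(c\,t^s/s!)$.
Since $(0,t^s)=d(t^{s+1})/(s+1)$, it follows from \eqref{E:gauge} that $\ell_{\tau,c}=c_1\ell_0$.
This proves the last assertion, and shows $W_{s-1}\neq W$.
\end{proof}

Below the top order, a corrugation of the usual kind suffices.

\begin{lemma}\label{L:corr}
Let $1\leq j<s$.
Suppose $U\subseteq Q$ is open, $h\colon U\to\R$ is smooth, $c\in\R^2$, and $\ell:=\ell_{dh,c}\colon U\to W_j^*$ is nowhere zero.
Let $F\colon Q\to\GL(W)$ be smooth and $v\in C_c^\infty(U,W)$.
Then there exist a $W$-valued pair $\beta$ and a smooth map $F'\colon Q\to\GL(W)$ such that $\beta$ and $F'-F$ are compactly supported in $U$, and
$$
F+v\otimes\ell+D\beta=F'\quad\text{on $W_j$.}
$$
\end{lemma}

\begin{proof}
By Lemma~\ref{L:symbol} we may write $W=W_j\oplus\R w''\oplus W'$ with $w''\neq0$.
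Choose $w'\colon U\to W_j$ with $\ell(w')=1$.
Identify the span of $w'$ and $w''$ with $\C$, sending them to $1$ and $i$.
For $\zeta\in\C^\times$, let $R(\zeta)\in\GL(W)$ be multiplication by $\zeta$ on this plane, and the identity on $\ker\ell\oplus W'$.
Extend $\ell$ by zero on $\R w''\oplus W'$.

Choose $\chi_0\in C_c^\infty(U,[0,1])$ with $\chi_0=1$ on $\supp v$.
Let $\alpha>0$ be smaller than the first positive zero of the Bessel function $J_0(\alpha)=\frac1{2\pi}\int_0^{2\pi}e^{i\alpha\sin\theta}d\theta$, and put
$$
R(x,\theta):=R\Bigl(e^{i\alpha\chi_0(x)\sin\theta}/J_0(\alpha\chi_0(x))\Bigr).
$$
This has mean value $I$ with respect to $\theta$.
On $\supp v$ the form $\ell R^{-1}$ is of size $O(J_0(\alpha))$.
Hence we may fix $\alpha$ so close to the zero of $J_0$ that
\begin{equation}\label{E:FR}
FR+v\otimes\ell=(F+v\otimes\ell R^{-1})R
\end{equation}
is invertible for all $x$ and $\theta$.

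Let $\Psi(x,\theta)$ be $2\pi$-periodic in $\theta$, of mean zero, with $\partial_\theta^j\Psi=F(Rw'-w')$.
Put $\beta(x):=\eps^j\Psi(x,h(x)/\eps)\,c$.
For $w\in W_j$ we obtain, with $R$ evaluated at $\theta=h/\eps$,
$$
D_w\beta=\ell(w)F(Rw'-w')+O(\eps)=F(R-I)w+O(\eps).
$$
Thus $F+v\otimes\ell+D\beta$ agrees on $W_j$ with \eqref{E:FR} up to an error of size $O(\eps)$ supported in $\supp\chi_0$.
Extend the error by zero on $\R w''\oplus W'$ and add it to \eqref{E:FR}.
For small $\eps$ the result $F'$ is invertible.
\end{proof}

Let us turn to the top order, where no column is left to be changed for free.
Fix a basis $X,Y$ of $\foe_1$.
On the plane with coordinates $(t,z)$ consider the vector fields
$$
X=\frac{t^{s-1}}{(s-1)!}\,\partial_z,\qquad Y=\partial_t.
$$
They generate a Lie algebra of complete vector fields in which all brackets of length $s+1$ vanish.
Hence $G$ acts on the plane from the right.
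For $k\in\Z$, the orbit map through $(-k,0)$ has the form $(t-k,z_k)\colon G\to\R^2$.
It intertwines the vector fields, so pulling back along it commutes with $D$.

Assign weight $1$ to $t$ and weight $s$ to $z$.
Then $X$ and $Y$ are homogeneous of degree $-1$.
The operator $a\mapsto D(a,0)$ on the plane is homogeneous of degree $-s$, has order at most $s$, and its coefficients are polynomials in $t$.
Consequently,
\begin{equation}\label{E:plane}
D(a,0)=(\partial_t^sa)\,\ell_0+\sum_{i\geq1}\sum_{0\leq j<s}t^{(i-1)s+j}(\partial_z^i\partial_t^ja)\,\ell_{ij},
\end{equation}
a finite sum with constant $\ell_{ij}\in W^*$.
We put $\ell_1:=\ell_{10}=D(z,0)$.
For
$$
w_0:=\ad_Y^sX\qquad\text{and}\qquad w_1:=[\ad_Y^{s-1}X,X]
$$
formula \eqref{E:D} gives $D_{w_0}(a,0)=\partial_t^sa$ and $D_{w_1}(a,0)=\partial_za-X\partial_t^{s-1}a$.
Since $s\geq2$, we conclude that $w_0,w_1$ are dual to $\ell_0,\ell_1$.

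Let $\omega_\mu\geq0$ be a mollifier on $\R$ supported in $[-\mu,\mu]$, where $0<\mu<1/4$.
Fix a smooth function $\chi\colon\R\to[0,1]$ which vanishes on $(-\infty,1/4]$ and equals $1$ on $[1/2,\infty)$.
The next lemma permits us to move a constant multiple of $\ell_0$ into small neighborhoods of the submanifolds $\{t=k,\ z_k=l\}$, where $k,l\in\Z$.

\begin{lemma}\label{L:conc}
Let $\psi\colon\R\to\R$ be smooth, $1$-periodic and of mean zero, and put
$$
f_\mu:=\sum_{k\in\Z}\omega_\mu(t-k)\bigl(1+\psi(z_k)\bigr).
$$
There exist real valued pairs $\beta_\mu$ on $G$, each having bounded horizontal derivatives of every order, such that
$D\beta_\mu-(f_\mu-1)\ell_0\to0$ uniformly on $G$, as $\mu\to0$.
\end{lemma}

\begin{proof}
Let $\tilde\psi$ be a periodic primitive of $\psi$.
Put $H(t):=\max(t,0)^{s-1}/(s-1)!$ and $H_\mu:=H*\omega_\mu$, so that $H_\mu^{(s)}=\omega_\mu$.
Note that
\begin{equation}\label{E:exact}
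\bigl(\psi(z)H(t),0\bigr)=d\tilde\psi\quad\text{on $\{t>0\}$.}
\end{equation}
Consider the following smooth pair on the plane:
$$
\gamma_\mu:=\Bigl(\psi(z)\bigl(H_\mu+\chi\cdot(H-H_\mu)\bigr)(t),\,0\Bigr)-d\bigl(\chi(t)\tilde\psi(z)\bigr).
$$
It is periodic in $z$.
It vanishes for $t\leq-\mu$ and, by \eqref{E:exact}, for $t\geq1/2$.

We compute $D\gamma_\mu$ on the strip $|t|\leq1$.
The last summand contributes nothing, see \eqref{E:gauge}.
The term involving $\chi\cdot(H-H_\mu)$ tends to zero with all derivatives.
To $a=\psi H_\mu$ we apply \eqref{E:plane}.
The first term gives $\psi\omega_\mu\ell_0$.
For $0\leq j<s$ the functions $t^jH_\mu^{(j)}$ converge uniformly to $t^jH^{(j)}$.
Indeed, $H^{(j)}$ is continuous for $j<s-1$, and the jump of $H^{(s-1)}$ is damped by the factor $t^{s-1}$.
Hence the double sum in \eqref{E:plane} converges uniformly to a continuous function which coincides with $D(\psi H,0)$ for $t\neq0$.
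This limit vanishes for $t<0$ trivially, and for $t>0$ by \eqref{E:exact} and \eqref{E:gauge}.
Therefore, uniformly on the plane,
$$
D\gamma_\mu=\psi(z)\omega_\mu(t)\ell_0+o(1).
$$

Let $a_\mu$ be a $1$-periodic function with $a_\mu^{(s)}(t)=\sum_k\omega_\mu(t-k)-1$.
Then
$$
\beta_\mu:=\bigl(a_\mu(t),0\bigr)+\sum_{k\in\Z}\gamma_\mu(t-k,z_k)
$$
has the required properties, for the terms of the last sum have disjoint supports.
\end{proof}

Let $\delta_\lambda$ denote the dilation of $G$, that is, the automorphism which multiplies $X$ and $Y$ by $\lambda$.
We will use it as follows.
Let $x$ vary in $G\times\R^q$ and write $g(x)$ for its first component.
Suppose $\gamma(x,g)$ is a pair which depends smoothly on $x$ and on $g\in G$, vanishes for $x$ outside a compact set, and has bounded horizontal derivatives of every order in both variables.
Put $\beta(x):=\eps^s\gamma\bigl(x,\delta_{1/\eps}g(x)\bigr)$.
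By the chain rule, the horizontal derivatives of $\beta$ of order less than $s$ are $O(\eps)$, and
\begin{equation}\label{E:scale}
D\beta(x)=\bigl(D\gamma(x,\cdot)\bigr)\bigl(\delta_{1/\eps}g(x)\bigr)+O(\eps).
\end{equation}

\begin{lemma}\label{L:top}
Let $U\subseteq Q$ be an open set over which the covering $G\times\R\to Q$ admits a section.
Let $F\colon Q\to\GL(W)$ be smooth and $v\in C_c^\infty(U,W)$.
Then there exists a $W$-valued pair $\beta$, compactly supported in $U$, such that $F+v\otimes\ell_0+D\beta$ is invertible at every point.
\end{lemma}

\begin{proof}
We regard $U$ as a subset of $G\times\R$.
Equip $W$ with a Euclidean structure for which $w_0,w_1$ are orthonormal and orthogonal to $\ker\ell_0\cap\ker\ell_1$.
Let $R_\theta\in\GL(W)$ be the rotation by the angle $\theta$ in the plane spanned by $w_0$ and $w_1$, and let $\Pi:=w_0\otimes\ell_0$.
Choose $\chi_0,\chi_1\in C_c^\infty(U,[0,1])$ such that $\chi_0=1$ on $\supp v$ and $\chi_1=1$ on $\supp\chi_0$.
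Fix $c>0$ such that $F(x)+Z$ is invertible whenever $x\in\supp\chi_1$ and $\|Z\|\leq c$.
Fix $\alpha>0$ with $|v|/(1+\alpha)\leq c/4$, and put
$$
T(x,\theta):=R_\theta\bigl(I+\alpha\chi_0(x)\Pi\bigr).
$$
As $T(x,\theta)-T(x,0)$ vanishes on $\ker\ell_0\cap\ker\ell_1$, we may write
$$
F(x)\bigl(T(x,\theta)-T(x,0)\bigr)=u_0(x,\theta)\otimes\ell_0+u_1(x,\theta)\otimes\ell_1,
$$
where $u_0$ and $u_1$ are $W$-valued and vanish for $\theta=0$.

We first realize this rotation near the origin of the plane.
Put
$$
\varrho:=(t^{2s}+z^2)^{1/2s}\qquad\text{and}\qquad\Lambda:=\chi(-\nu\log\varrho).
$$
For small $\nu>0$, the function $\Lambda$ is smooth, equals $1$ near the origin, and is supported in the square $|t|,|z|<1/4$.
By homogeneity, its horizontal derivatives of order $i\geq1$ are $O(\nu\varrho^{-i})$.
Define
$$
a(x;t,z):=u_0(x,\theta)\frac{t^s}{s!}+u_1(x,\theta)z,\qquad\text{where }\theta:=\pi\chi_1(x)\Lambda(t,z).
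$$
The horizontal derivatives of $t^s$ and $z$ of order $s-i$ are $O(\varrho^i)$.
Hence, for fixed $x$, every term in $D(a,0)$ in which $\theta$ is differentiated is $O(\nu)$, and
\begin{equation}\label{E:rot}
D\bigl(a(x;\cdot),0\bigr)=F(x)\bigl(T(x,\theta)-T(x,0)\bigr)+O(\nu),
\end{equation}
uniformly in $x,t,z$.
Fix $\nu$ such that this error is at most $c/4$.

Choose $0<\mu_0<1/4$ such that $\Lambda=1$ on $[-\mu_0,\mu_0]^2$.
Choose $\psi$ as in Lemma~\ref{L:conc} such that $1+\psi$ is non-negative and supported in $\Z+[-\mu_0,\mu_0]$.
For $\mu<\mu_0$, define functions on $U\times G$ by
\begin{align*}
\gamma(x,\cdot)&:=\sum_{k,l\in\Z}\bigl(a(x;t-k,z_k-l),0\bigr)-\alpha\chi_0(x)F(x)w_0\,\beta_\mu,\\
\Theta(x,\cdot)&:=\pi\chi_1(x)\sum_{k,l\in\Z}\Lambda(t-k,z_k-l).
\end{align*}
The terms in each sum have disjoint supports.
By \eqref{E:rot} and Lemma~\ref{L:conc}, we may fix $\mu$ so small that, up to an error of norm at most $c/2$, the expression $F(x)+D\gamma(x,\cdot)$ equals $F(x)S$, where
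$$
S:=I+T(x,\Theta)-T(x,0)-\alpha\chi_0(f_\mu-1)\Pi=T(x,\Theta)-\alpha\chi_0f_\mu\Pi.
$$
Wherever $\chi_0f_\mu\neq0$ we have $\Theta=\pi$, and hence $-\Pi=R_\Theta\Pi$.
Therefore
$$
S=R_\Theta\bigl(I+\alpha\chi_0(1+f_\mu)\Pi\bigr).
$$
Since $f_\mu\geq0$, this is invertible with $\|S^{-1}\|\leq1$.
Moreover, $\|\ell_0S^{-1}\|\leq1/(1+\alpha)$ for $x\in\supp v$.

Now put $\beta(x):=\eps^s\gamma(x,\delta_{1/\eps}g(x))$, and evaluate $S$ at $(x,\delta_{1/\eps}g(x))$.
By \eqref{E:scale}, for small $\eps$ we have $F+D\beta=FS+Z$ with $\|Z\|\leq3c/4$.
Thus
$$
F+v\otimes\ell_0+D\beta=\bigl(F+v\otimes\ell_0S^{-1}+ZS^{-1}\bigr)S
$$
is invertible on $\supp\chi_1$.
Outside this set, $v$ and $\beta$ vanish.
\end{proof}

We can now prove Theorem~\ref{T:linear}.
We show by induction on $j$ that there is a pair $\beta$ with
$$
F+\Delta+D\beta=F_j+\Delta_j,
$$
where $F_j$ is invertible, $\Delta_j$ vanishes on $W_j$, and $\beta$, $F_j-F$, $\Delta_j$ are compactly supported in $O$.
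For $j=0$ take $\beta=0$, since $W_0=0$.
For $j=s$ this is the theorem.

Suppose the statement holds for $j-1$.
Near each point of $O$, the annihilator of $W_{j-1}$ in $W_j^*$ has a frame consisting of forms $\ell_{dh,c}$.
If $j=s$, we take the constant forms provided by Lemma~\ref{L:symbol}.
Using a partition of unity, we write $\Delta_{j-1}|_{W_j}$ as a finite sum of terms $v\otimes\ell$, where each $\ell$ is such a form and each $v$ is supported in a small open subset of $O$.
Starting with $F_{j-1}$, we absorb these terms one after the other, using Lemma~\ref{L:corr} if $j<s$, and Lemma~\ref{L:top} if $j=s$.
This yields a pair $\beta'$ and an invertible $F_j$ such that $F_{j-1}+\Delta_{j-1}+D\beta'=F_j$ on $W_j$.
We let $\Delta_j$ be the difference of the two sides on $W$, and replace $\beta$ by $\beta+\beta'$.
This completes the induction, and the proof of Theorem~\ref{T:linear}.

Only the following consequence will be needed later on.
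We fix a norm on $W$.

\begin{lemma}\label{L:expand}
There is a constant $C\geq1$ with the following property.
Suppose $K_1,K_2\subseteq G\times\R^q$ are compact, $K_1$ lies in the interior of $K_2$, and $\kappa,\nu>0$.
Then there exists a $W$-valued pair $\gamma$, supported in the interior of $K_2$, such that:
\begin{enumerate}[(a)]
\item $I+D\gamma$ is invertible and $\|(I+D\gamma)^{-1}\|\leq C$ everywhere.
\item $\|(I+D\gamma)^{-1}\|\leq\kappa$ on $K_1$.
\item The horizontal derivatives of $\gamma$ of orders $0,\dotsc,s-1$ are bounded by $\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\lambda$ denote the coordinate on the second factor of $Q$.
Choose a smooth function $\phi$, compactly supported in $(0,2)$, with $\phi(1)=1$ and $0\leq\phi<1$ on $[0,1)$.
Apply Theorem~\ref{T:linear} to $F=I$ and $\Delta=-\phi(\lambda)I$.
We obtain a smooth family of $\Gamma$-invariant pairs $\beta_\lambda$ on $G$, vanishing for $\lambda$ near $0$, such that $(1-\phi(\lambda))I+D\beta_\lambda$ is invertible.
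By compactness, the inverses are bounded by some $C_0\geq1$ for $0\leq\lambda\leq1$.
For $0\leq\lambda<1$, the pairs $\gamma_\lambda:=\beta_\lambda/(1-\phi(\lambda))$ thus satisfy
$$
\|(I+D\gamma_\lambda)^{-1}\|\leq C_0(1-\phi(\lambda)).
$$
Put $C:=2C_0$.
Choose $\lambda_0<1$ with $C(1-\phi(\lambda_0))\leq\kappa$.
Choose a smooth function $\lambda\colon G\times\R^q\to[0,\lambda_0]$ which equals $\lambda_0$ on $K_1$ and is supported in the interior of $K_2$.
By \eqref{E:scale}, the pair $\gamma(x):=\eps^s\gamma_{\lambda(x)}(\delta_{1/\eps}g(x))$ has the desired properties if $\eps$ is small.
\end{proof}

\section{The h-principle}\label{S:h}

In this section we prove Theorem~\ref{T:main}.
A family of distributions on $M$ will be regarded as a distribution on $M\times P$ tangent to the slices $M\times\{p\}$.
We continue to write $TM$ for the tangent bundle of the slices.

The first step is classical.
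A first order relation is called ample if its intersection with every principal subspace is either empty, or has the property that each path component has the whole subspace as its convex hull.
By Gromov's convex integration theorem, open ample relations satisfy the parametric, relative and $C^0$-dense h-principle, see \cite[Theorem~18.4.1]{EM02}.

\begin{lemma}\label{L:ample}
If $n\geq4$, then the open relation $L_2(\xi)\neq0$ in $J^1\Gr_2(M)$ is ample.
\end{lemma}

\begin{proof}
Changing a $1$-jet by $\tau\otimes\varphi$, where $\tau\in T^*M$ and $\varphi\in\Hom(\xi,TM/\xi)$, changes $L_2(\xi)([X,Y])$ by $\tau(X)\varphi(Y)-\tau(Y)\varphi(X)$.
If $\tau|_\xi=0$, then $L_2$ is constant on the principal subspace.
Otherwise it vanishes on an affine subspace of codimension $n-2\geq2$.
\end{proof}

For the remaining steps, let $2\leq s<r$, and suppose $\xi$ is generic up to step $s$.
Let $U\subseteq M\times P$ be a product of coordinate balls.
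Over $U$, choose a frame $X,Y$ of $\xi$, and sections $N_1,\dotsc,N_m$ of $TM$ which form a frame of a complement to $\xi^s$.
In these frames, $L_{s+1}(\xi)$ becomes a function $L(\xi)\colon U\to\Hom(W,\R^m)$.
For an $\R^m$-valued pair $\beta=(a,b)$, let $\xi_\beta$ be the distribution with frame
$$
X+a\cdot N,\qquad Y+b\cdot N,
$$
where $a\cdot N=\sum_ia_iN_i$.
If $\xi_\beta$ is generic up to step $s$ and the $N_i$ span a complement to $\xi_\beta^s$, we call $\beta$ \emph{admissible}.
In this case we express $L_{s+1}(\xi_\beta)$ as a function $L(\xi_\beta)\colon U\to\Hom(W,\R^m)$, using the above frame of $\xi_\beta$ and the $N_i$.

\begin{lemma}\label{L:local}
Suppose $F,\Delta\colon U\to\Hom(W,\R^m)$ are smooth, $F$ has maximal rank everywhere, and $\Delta$ has compact support.
Let $O\subseteq U$ be an open neighborhood of $\supp\Delta$.
Then there exists an arbitrarily $C^0$-small admissible pair $\beta$, compactly supported in $O$, such that
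$$
F+\Delta+L(\xi_\beta)-L(\xi)
$$
has maximal rank everywhere.
\end{lemma}

To prepare for the proof, we choose a frame $E_1,E_2,\dotsc$ of $TU$ as follows.
The first $n_s$ vector fields are $E_i=w_i(X,Y)$, where $w_1=X$, $w_2=Y$, $w_3,\dotsc$ now denotes a homogeneous basis of $\foe_1\oplus\dots\oplus\foe_s$.
They are followed by $N_1,\dotsc,N_m$, and by coordinate vector fields on $P$.
For $i\leq n_s$, let $e_i$ be the length of $w_i$.
To the remaining $q:=m+\dim P$ vector fields we assign the weight $e_i:=s$.
For $\eps>0$ put
$$
\hat E_i:=\eps^{e_i}E_i,\qquad\hat X:=\eps X,\qquad\hat Y:=\eps Y,\qquad\hat N_i:=\eps^sN_i.
$$
We identify $\hat G:=G\times\R^q$ with its Lie algebra by means of the exponential map, and use the coordinates $x_i$ given by the basis $w_i$ and the standard basis of $\R^q$.
For $p\in U$, let
$$
\Phi_p(x):=\exp\Bigl(\sum_ix_i\hat E_i\Bigr)(p),
$$
where $\exp$ denotes the flow at time one.

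\begin{lemma}\label{L:chart}
Let $K\subseteq U$ be compact, and let $\Omega\subseteq\hat G$ be a bounded open set.
For small $\eps$, the maps $\Phi_p$, $p\in K$, are embeddings on $\Omega$.
As $\eps\to0$, the vector fields $\Phi_p^*\hat E_i$ converge to the corresponding left invariant vector fields on $\hat G$, with all derivatives, uniformly on $\Omega$ and uniformly in $p\in K$.
\end{lemma}

\begin{proof}
The map $\Phi_p$ is the composition of the contraction $x_i\mapsto\eps^{e_i}x_i$ with a chart at $p$ that does not depend on $\eps$.
This gives the first assertion.

If $c_{ij}^k$ are the structure functions of the frame $E_i$, then those of $\hat E_i$ are $\hat c_{ij}^k=\eps^{e_i+e_j-e_k}c_{ij}^k$.
For $e_i+e_j\leq s$ these are exactly the structure constants of $\goe$.
For $e_i+e_j>s$ the exponent is positive, since $e_k\leq s$.
Hence $\hat c\circ\Phi_p$ converges to the structure constants of $\hat G$, with all derivatives, uniformly on bounded sets and in $p$.

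Let $\vartheta$ denote the pull back by $\Phi_p$ of the coframe dual to $\hat E_i$.
We have $\vartheta_{ux}(x)=x$.
By the structure equation, $V(u):=u\,\vartheta_{ux}(y)$ solves the linear equation
$$
V'(u)=y-\hat c\bigl(\Phi_p(ux)\bigr)\bigl(x,V(u)\bigr),\qquad V(0)=0.
$$
The Maurer--Cartan form of $\hat G$ is determined by the same equation with the limiting coefficients.
Therefore $\vartheta$ converges to it in the asserted sense.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{L:local}]
We may assume that $O$ has compact closure in $U$.
Put $K:=\supp\Delta$.
Fix $c>0$ such that $F(x)+Z$ has maximal rank whenever $x\in O$ and $\|Z\|\leq c$.
Let $D^\eps$ denote the operator \eqref{E:D} formed with $\hat X$ and $\hat Y$.
A function depending on $\eps$ will be called \emph{tame} if it is bounded on $O$, uniformly in $\eps$, and the same is true of each of its iterated derivatives along the $\hat E_i$.
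A vector field is called tame if its coefficients in the frame $\hat E_i$ are tame.
The structure functions $\hat c_{ij}^k$ are tame, so brackets of tame vector fields are tame.

We first cover $K$ by charts.
Equip $U$ with the Riemannian metric for which the $\hat E_i$ are orthonormal, and $\hat G$ with the corresponding left invariant metric.
Let $B_\rho\subseteq\hat G$ be the closed ball of radius $\rho$ about the identity.
By Lemma~\ref{L:chart}, for small $\eps$ the maps $\Phi_p$, $p\in K$, are as close to isometries on $B_{10}$ as we wish, and $\Phi_p(B_{10})\subseteq O$.
Choose a maximal set of points $p_i\in K$ with mutual distances at least $1$.
Then the sets $\Phi_{p_i}(B_2)$ cover $K$.
If $\Phi_{p_i}(B_3)$ meets $\Phi_{p_k}(B_3)$, then $\Phi_{p_k}(B_{1/4})\subseteq\Phi_{p_i}(B_{10})$, and the sets $\Phi_{p_k}(B_{1/4})$ are mutually disjoint.
Comparing volumes, we see that for given $i$ the number of such $k$ is bounded by an integer $J$ which does not depend on $\eps$.
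Hence the points $p_i$ can be divided into $J$ classes such that, within each class, the sets $\Phi_{p_i}(B_3)$ are disjoint.

Let $C$ be the constant in Lemma~\ref{L:expand}, and fix $\kappa>0$ such that
\begin{equation}\label{E:kappa}
2\kappa(2C)^{J-1}\sup\|\Delta\|\leq c/3.
\end{equation}
For $j=1,\dotsc,J$, let $\gamma^j$ be a pair on $\hat G$ as in Lemma~\ref{L:expand}, for $K_1=B_2$, $K_2=B_3$, this $\kappa$, and a number $\nu_j>0$ to be specified in a moment.
Let $\gamma_j$ be the sum of the pairs $\gamma^j\circ\Phi_{p_i}^{-1}$, extended by zero, over all points $p_i$ in the $j$-th class.
Put
$$
S_j:=I+D^\eps\gamma_j,\qquad T_0:=I,\qquad T_j:=T_{j-1}S_j.
$$
By Lemma~\ref{L:chart}, $\gamma_j$ and $S_j$ are tame, and the following holds for small $\eps$.
The derivatives of $\gamma_j$ along $\hat X$ and $\hat Y$ of order less than $s$ are bounded by $2\nu_j$.
Moreover, $\|S_j^{-1}\|\leq2C$ everywhere, and $\|S_j^{-1}\|\leq2\kappa$ on $\Phi_{p_i}(B_2)$ if $p_i$ is in the $j$-th class.
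Consequently,
\begin{equation}\label{E:TJ}
\|T_J^{-1}\|\leq(2C)^J\text{ on $U$},\qquad\|T_J^{-1}\|\leq2\kappa(2C)^{J-1}\text{ on $K$}.
\end{equation}
By the Leibniz rule,
$$
D^\eps(FT_{j-1}\gamma_j)=FT_{j-1}(S_j-I)+Z_j=FT_j-FT_{j-1}+Z_j,\qquad\|Z_j\|\leq C_j\nu_j.
$$
Here $C_j$ depends on bounds for the derivatives of $FT_{j-1}$, and hence on $\gamma^1,\dotsc,\gamma^{j-1}$, but neither on $\gamma^j$ nor on $\eps$.
We may therefore choose $\nu_1,\gamma^1,\nu_2,\gamma^2,\dotsc$ in this order such that $C_j\nu_j\leq c/(3J(2C)^J)$.
From now on only $\eps$ varies.
The $\R^m$-valued pair
$$
\hat\beta=(\hat a,\hat b):=\sum_{j=1}^JFT_{j-1}\gamma_j
$$
is tame, compactly supported in $O$, and satisfies
\begin{equation}\label{E:FT}
F+D^\eps\hat\beta=FT_J+Z,\qquad\|Z\|\leq\frac c{3(2C)^J}.
\end{equation}

Put $\beta:=\eps^s\hat\beta$.
This tends to zero uniformly, and $\xi_\beta$ is spanned by
$$
X':=\hat X+\eps\hat a\cdot\hat N\qquad\text{and}\qquad Y':=\hat Y+\eps\hat b\cdot\hat N.
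$$
We write $O(\eps^k)$ for $\eps^k$ times a tame function or vector field.
For each Lie monomial $w$ the vector field $w(\hat X,\hat Y)$ is tame.
Moreover, $[w(\hat X,\hat Y),\hat N_i]=O(\eps)$, because this is a fixed vector field multiplied by a power of $\eps$ exceeding $s$.
Induction on the length of $w$, using \eqref{E:D}, thus gives
\begin{equation}\label{E:expand}
w(X',Y')=w(\hat X,\hat Y)+\eps(D^\eps_w\hat\beta)\cdot\hat N+O(\eps^2).
\end{equation}
All vector fields in this formula are sections of $TM$.
In particular, $w_i(X',Y')=\hat E_i+O(\eps)$ for $i\leq n_s$.
Hence $\beta$ is admissible for small $\eps$.
For $w\in W$ we have
$$
w(\hat X,\hat Y)=\eps^{s+1}w(X,Y)=\eps\bigl(L(\xi)w\bigr)\cdot\hat N+\eps\sum_{i\leq n_s}h_i\hat E_i
$$
with tame functions $h_i$.
Modulo $\xi_\beta^s$, the fields $\hat E_i$, $i\leq n_s$, are linear combinations of $\hat N_1,\dotsc,\hat N_m$ with coefficients of size $O(\eps)$.
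Reducing \eqref{E:expand} modulo $\xi_\beta^s$ and dividing by $\eps^{s+1}$, we obtain
$$
L(\xi_\beta)=L(\xi)+D^\eps\hat\beta+O(\eps)\quad\text{on $O$.}
$$
Together with \eqref{E:FT} this shows that, for small $\eps$,
$$
F+\Delta+L(\xi_\beta)-L(\xi)=\bigl(F+(\Delta+Z')T_J^{-1}\bigr)T_J,\qquad\|Z'\|\leq\frac{2c}{3(2C)^J}.
$$
By \eqref{E:kappa} and \eqref{E:TJ} we have $\|(\Delta+Z')T_J^{-1}\|\leq c$.
Hence the left hand side has maximal rank on $O$.
Outside $O$ it equals $F$.
\end{proof}

We are now ready to prove Theorem~\ref{T:main}.
Every $\sigma$ is holonomic up to step one.
It therefore suffices to show that a family $\sigma$ which is holonomic up to step $s<r$ everywhere can be made holonomic up to step $s+1$, by a homotopy satisfying (a) and (c).
It is enough to construct this homotopy for the truncation $(\xi,F_2,\dotsc,F_{s+1})$.
Indeed, $\mathcal A\to\mathcal A_{s+1}$ is a fiber bundle, so the homotopy then lifts to $\mathcal A$, relative to a neighborhood of $A$.

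Suppose $s=1$.
Over each point of $\Gr_2(M)$, the Levi map is a surjective affine map from the space of $1$-jets to $\Hom(\Lambda^2\xi,TM/\xi)$.
Using a partition of unity, we lift $(\xi,F_2)$ to a formal solution of the relation in Lemma~\ref{L:ample} which coincides with $j^1\xi$ near $A$.
Gromov's theorem provides the required homotopy.

Suppose $s\geq2$, and consider the defect $L_{s+1}(\xi)-F_{s+1}$.
It vanishes near $A$.
Choose a locally finite family of relatively compact products of coordinate balls $U_i\subseteq M\times P$, all disjoint from a fixed neighborhood of $A$, and functions $\rho_i\in C_c^\infty(U_i)$ such that the sets $\{\rho_i=1\}$ cover the support of the defect.
We will treat the $U_i$ one at a time.

Choose frames over $U_i$ as above, for the current distribution $\xi$, and let $F\colon U_i\to\Hom(W,\R^m)$ represent the current $F_{s+1}$.
Let $\phi$ be a smooth function, compactly supported in $(0,2)$, with $\phi(1)=1$.
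We apply Lemma~\ref{L:local} with one additional parameter $u\in\R$, to
$$
\Delta:=\phi(u)\rho_i\bigl(L(\xi)-F\bigr)\qquad\text{and}\qquad O:=U_i\times(0,2).
$$
This gives distributions $\xi_u$ which are generic up to step $s$, and maps of maximal rank,
$$
F^u:=F+\Delta+L(\xi_u)-L(\xi).
$$
For $0\leq u\leq1$, the tuples $(\xi_u,L_2(\xi_u),\dotsc,L_s(\xi_u),F^u)$ form a homotopy of sections of $\mathcal A_{s+1}$.
It starts at the current section, and is stationary outside a compact subset of $U_i$.
At its end the defect is
$$
L(\xi_1)-F^1=(1-\rho_i)\bigl(L(\xi)-F\bigr).
$$
Thus the new defect vanishes wherever the old one did, and also on $\{\rho_i=1\}$.

We concatenate these homotopies.
By local finiteness, only finitely many of them affect any given compact set, so the result is again a smooth homotopy.
It is stationary near $A$, and ends at a section whose defect vanishes identically.
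Since each $\beta$ can be taken arbitrarily $C^0$-small, we can also arrange (c).
This completes the proof of Theorem~\ref{T:main}.

\section{Existence and classification}\label{S:app}

Let us first return to dimension five.
Let $k(M)\in\Z_2$ denote the Kervaire semi-characteristic, and $\frac12p_1(M)$ the first fractional Pontryagin class.

\begin{corollary}\label{C:cartan}
Let $M$ be a $5$-manifold.

a) The space of distributions of Cartan type on $M$ is weakly homotopy equivalent to $\Gamma(\mathcal A)$.
If $M$ is parallelizable, it is weakly homotopy equivalent to the space of maps from $M$ to ${\rm O}(5)/{\rm O}(2)$, where ${\rm O}(2)$ is embedded by $g\mapsto g\oplus\det(g)\oplus\det(g)g$.

b) A distribution of Cartan type defined near the boundary of a closed ball in $M$ extends across the ball iff the associated section of $\mathcal A$ extends.

c) A $2$-plane bundle $\xi$ over $M$ is isomorphic to a distribution of Cartan type iff $TM\cong\xi\oplus\Lambda^2\xi\oplus(\xi\otimes\Lambda^2\xi)$.
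If $M$ is closed and connected and $\xi$ is orientable, this is the case iff $M$ is spinnable, $\frac12p_1(M)=e(\xi)^2$, and $k(M)=0$.
\end{corollary}

\begin{proof}
The group $\GL(5)$ acts transitively on the fiber of $\mathcal A$.
The stabilizer consists of the block triangular matrices with diagonal $g\oplus\det(g)\oplus\det(g)g$, where $g\in\GL(2)$, and it retracts onto ${\rm O}(2)$.
Thus (a), (b), and the first assertion in (c) follow from Theorem~\ref{T:main}.
According to \cite[Theorem~1(b)]{DH19}, the three conditions in (c) characterize the existence of the isomorphism in the closed orientable case.
\end{proof}

The existence statement in (c), and the bijection on path components in (a), are the statements found in \cite{A25}.
The two examples below use the $C^0$-dense and the relative form of the h-principle.

\begin{example}[$\Sigma\times N$]
Let $\Sigma$ be any closed surface and $N$ a closed orientable $3$-manifold.
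It is shown in \cite[Section~4]{DH19} that the plane field $\xi$ tangent to the leaves $\Sigma\times*$ satisfies $T(\Sigma\times N)/\xi\cong\Lambda^2\xi\oplus(\xi\otimes\Lambda^2\xi)$.
By Theorem~\ref{T:main} it is a $C^0$-limit of distributions of Cartan type.
In particular, $\Sigma\times N$ carries such a distribution transverse to the fibers $*\times N$.
The constructions in \cite{DH19} achieve this for the sphere, the projective plane, the torus and the Klein bottle.
\end{example}

\begin{example}[$\R^2\times T^3$]
In \cite[Corollary~2]{DH19} one finds a principal $T^3$-connection of Cartan type over $\R^2\setminus0$ whose restriction to the complement of the open unit disk does not extend to a principal connection of Cartan type over $\R^2$.
Its curvature $f\,dx\,dy$ does extend smoothly across the puncture, with $f$, $\partial_xf$, $\partial_yf$ linearly independent.
Extend the plane field in any way transverse to the fibers, and use these three functions to define $F_2$ and $F_3$.
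This gives a formal extension.
By Theorem~\ref{T:main} there is an extension of Cartan type.
The obstruction therefore disappears once $T^3$-invariance is given up.
\end{example}

Del Pino and Vogel \cite{PV20} showed that every formal Engel structure on a closed $4$-manifold is homotopic to an overtwisted Engel structure.
Combining this with the case $n=4$ of Theorem~\ref{T:main}, we obtain:

\begin{corollary}\label{C:engel}
On every $4$-manifold, the inclusion of the space of Engel structures into the space of formal Engel structures is a weak homotopy equivalence.
In particular, every Engel structure on a closed $4$-manifold is homotopic, through Engel structures, to an overtwisted one.
\end{corollary}

Finally, a parallelization of $M$ trivializes the bundle $\mathcal A$, which then has a constant section.
Hence Theorem~\ref{T:main} answers the question of Kazarian and Shapiro in rank two:

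\begin{corollary}\label{C:KS}
Every parallelizable manifold of dimension at least four admits a rank two distribution of maximal growth.
\end{corollary}

\end{document}
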